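# Partial regularity and Besov regularity of solutions to Bellman equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions to uniformly elliptic Bellman equations have Hölder continuous second derivatives by the Evans–Krylov theorem. We ask how much more is true outside a small set, or in an integral sense. We prove that the Hessian is always differentiable outside a set of positive codimension. Our main result is that no gain is independent of the equation. For every $s>0$ we construct, in high dimension, a solution that has no expansion of order $2+s$ at any point of a Cantor set of almost full dimension. Its smoothness in any prescribed scale of Besov spaces, including the adaptivity scale, is arbitrarily close to two. Moreover, the set of points near which a solution is not $C^{2,s}$ can have positive measure. This answers the partial regularity question of Armstrong, Silvestre and Smart for Bellman equations.

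## 1 Introduction

We study solutions to the *Bellman equation*

$$\inf_{A\in\mathcal A}\operatorname{tr}(A\,D^2u)=0\quad\text{in }\Omega\subset\mathbb R^n,\tag{1.1}$$

where $\mathcal A$ is a compact set of constant symmetric matrices with $I\le A\le\Lambda I$. Such equations describe optimally controlled diffusions, and they are the basic examples of concave fully nonlinear equations. Replacing $u$ by $-u$ gives the convex form. By the theorem of Evans [7] and Krylov [12], every viscosity solution is locally $C^{2,\alpha_0}$ for some $\alpha_0(n,\Lambda)>0$. The operator is only Lipschitz, so this cannot be improved by the usual bootstrap. Finding the optimal regularity is a well-known problem; see [9, Section 4.5].

A low Hölder exponent does little harm if the singularities are rare. For instance, the order of adaptive approximation in $L_p$ is governed by the smoothness in the *adaptivity scale* $B^\sigma_\tau(L_\tau)$, $1/\tau=\sigma/n+1/p$, of Besov spaces [6]. This smoothness is large when the singular set is thin. It is therefore important to know how large the singular set of a solution to (1.1) can be.

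For two operators, Brézis and Evans [2] proved that $u\in W^{3,2}$, and Caffarelli, De Silva and Savin [4] proved $u\in C^{2,1}$ in the plane. Fernández-Real [8] recently found homogeneous solutions of every degree in $(2,3)$ in $\mathbb R^4$, and one of degree about $2.886$ in $\mathbb R^2$. After adding dummy variables, these are singular along subspaces of codimension four and two. Their third derivatives are square integrable.

For operators of class $C^1$, Armstrong, Silvestre and Smart [1] showed that solutions are $C^{2,s}$ for all $s<1$ outside a closed set of dimension at most $n-\varepsilon$. They asked whether this holds for Bellman–Isaacs equations. Chu [5] gave a counterexample with an operator that is neither convex nor concave. He also proved that the points without an expansion of order $2+s$ always form a set of dimension at most $n-\varepsilon(1-s)$, and asked whether the factor $1-s$ can be removed. Gutiérrez and Huang [11] treat many nondifferentiable operators, but for Hölder exponents below $\alpha_0$. For (1.1), these works leave both questions open.

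Our results come in two parts. First, for all concave equations, the Hessian is differentiable outside a set of dimension at most $n-\varepsilon_0(n,\Lambda)$. Thus the pointwise form of partial regularity holds, and the factor $1-s$ can be removed in this class.

Second, we show that little more is true. Given $s>0$ and $n\ge Cs^{-4}$, the points without an expansion of order $2+s$ can form a set of dimension arbitrarily close to $n$. The same solutions have Besov smoothness less than $2+s$ for any prescribed integrability exponent. The form of partial regularity asked for in [1], with a closed singular set, fails altogether.

Section 2 fixes the notions of smoothness. The positive result is Theorem 3.1 in Section 3. Section 4 contains the counterexamples, Theorems 4.1 and 4.4. Their explicit building blocks are constructed in the Appendix (Section 5).

**Notation:** We write $Q_a=[-a,a]^n$, $\mathring Q_a$ for its interior, and $\langle z\rangle=1+|z|$. An *operator* is a real homogeneous second order differential operator with constant coefficients, and $\|B\|$ is the spectral norm of its coefficient matrix. The *jet* of $f$ at $z_0$ is $(f(z_0),\nabla f(z_0))$. The notation $a\lesssim b$ means $a\le Cb$.

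## 2 Function spaces and supporting operators

### 2.1 Pointwise smoothness and Besov spaces

For $0<s\le1$, let $\Sigma_s(u)$ be the set of points $z_0$ at which no polynomial $\mathcal P$ of degree at most two satisfies $u-\mathcal P=O(|z-z_0|^{2+s})$. Let $\operatorname{Sing}_s(u)$ be the set of points having no neighbourhood in which $u\in C^{2,s}$. It is closed and contains $\Sigma_s(u)$.

For $0<p\le\infty$, let $\omega_\ell(u,t)_p$ be the modulus of smoothness of order $\ell$ in $L_p(\Omega)$. A function $u\in L_p(\Omega)$ belongs to $B^\sigma_\infty(L_p(\Omega))$ if $\omega_\ell(u,t)_p\lesssim t^\sigma$, where $\ell>\sigma$. This space contains $B^\sigma_q(L_p(\Omega))$ for every $q$; see [6].

### 2.2 Supporting operators

**Definition 2.1.** An operator $A$ *supports* $u\in C^2(\Omega)$ at $z_0$ if $Au\ge0$ in $\Omega$ and $Au(z_0)=0$.

A function $u\in C^2(\Omega)$ solves some equation (1.1) if and only if it is supported at every point by an operator from a uniformly elliptic family. Indeed, after normalization, one takes for $\mathcal A$ the closure of that family.

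We will therefore construct the solution first and the equation afterwards, as in [16]. As in the constructions of convex integrands in [15, 18], quadratic separation from the supporting planes leaves room for perturbations.

## 3 A general bound for the singular set

Let $u$ solve (1.1), or any concave equation $F(D^2u)=0$ with ellipticity constants $1$ and $\Lambda$. We may assume $u\in C^2(\overline B_1)$. By concavity, for every $z_0$ there is a matrix $I\le A(z_0)\le\Lambda I$ with

$$\operatorname{tr}\big(A(z_0)(D^2u(z)-D^2u(z_0))\big)\ge0\quad\text{for all }z.\tag{3.1}$$

**Theorem 3.1.** *There is $\varepsilon_0=\varepsilon_0(n,\Lambda)>0$ such that every $u\in C^2(\overline B_1)$ satisfying (3.1) has the following properties.*

*(i) $D^2u\in B^2_\infty(L_p(B_{1/2}))$ for all $0<p<\varepsilon_0$.*

*(ii) $D^2u$ is differentiable outside a set of Hausdorff dimension at most $n-\varepsilon_0$. In particular, $\dim\Sigma_s(u)\le n-\varepsilon_0$ for all $0<s\le1$.*

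In [1, 5], the $W^{2,\varepsilon}$ estimate of Lin [13] is applied to the first derivatives of $u$. We apply it to the second derivatives. This gives only upper bounds, but (3.1) makes them two-sided, as in the proof of the Evans–Krylov theorem. The final counting argument follows [5].

*Proof (of Theorem 3.1).* *Step 1.* Assume $|D^2u|\le1$. By (3.1), centred second differences of $u$ are subsolutions of Pucci's maximal operator. Hence every $u_{ee}$ is a viscosity subsolution.

By [10, Lemma 17.13], there are finitely many unit vectors $e_l$ such that each $I\le A\le\Lambda I$ equals $\sum a_le_le_l^T$ with $1\lesssim a_l\lesssim1$. The matrices $e_le_l^T$ span the symmetric matrices.

Apply [1, Proposition 3.1] to each $-u_{e_le_l}$. For large $t$, it gives a set $G_t\subset B_{1/2}$ with $|B_{1/2}\setminus G_t|\lesssim t^{-\varepsilon_0}$ such that each $z_0\in G_t$ admits vectors $p_l$ with

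$$\phi_l(z):=u_{e_le_l}(z_0)+p_l\cdot(z-z_0)+t|z-z_0|^2-u_{e_le_l}(z)\ge0\quad\text{in }B_1 .$$

Take the coefficients $a_l$ of $A(z_0)$. Then (3.1) yields

$$0\le\sum a_l\phi_l(z)\le\Big(\sum a_lp_l\Big)\cdot(z-z_0)+Ct|z-z_0|^2 .$$

The linear term must vanish, so $0\le\phi_l\lesssim t|z-z_0|^2$. Thus there is an affine matrix function $\ell$ with

$$|D^2u(z)-\ell(z)|\lesssim t|z-z_0|^2\quad\text{in }B_1.\tag{3.2}$$

Third differences of $D^2u$ at $z_0$ with step $h$ are therefore $O(t|h|^2)$. Integration in $z_0$ proves (i).

*Step 2.* Fix $0<\theta<1$. Call a dyadic cube in $B_{1/2}$ of side $2^{-q}$ *bad* if it misses $G_t$ for $t=2^{q(1-\theta)}$. There are at most $C2^{q(n-\varepsilon_0(1-\theta))}$ bad cubes of this size. Hence the points lying in infinitely many bad cubes form a set of dimension at most $n-\varepsilon_0(1-\theta)$.

At any other point $z\in B_{1/2}$, (3.2) gives affine functions $\ell_q$ with $|D^2u-\ell_q|\lesssim2^{-q(1+\theta)}$ in $B_{2^{-q}}(z)$ for all large $q$. The slopes of $\ell_q$ converge geometrically, so $D^2u$ is differentiable at $z$. Letting $\theta\to0$ and covering $B_1$ by small balls proves (ii). ∎

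## 4 Solutions of low Besov regularity

**Theorem 4.1.** *Let $m\ge4$ be an integer, $n\ge10^4m^4$ and $0<\varepsilon<1/3$. Put $s=\frac2{m-1}+\varepsilon$. There are an equation (1.1), a solution $u\in C^2(Q)$ on a cube $Q\subset\mathbb R^n$, and a closed set $E\subset Q$ such that:*

*(i) $E\subset\Sigma_s(u)$ and $\dim E>n-\varepsilon$;*

*(ii) $u\notin B^\sigma_\infty(L_p(Q))$ whenever $0<p\le\infty$ and $\sigma\ge2+s+\varepsilon/p$;*

*(iii) $u\in C^4(Q\setminus E)$, and $D^3u\notin L_p(Q\setminus E)$ for all $p\ge\varepsilon$.*

**Remark 4.2.**

- (i) If $u$ belongs to $B^\sigma_\tau(L_\tau(Q))$ with $1/\tau=\sigma/n+1/p$, then $\sigma(1-\varepsilon/n)<2+s+\varepsilon/p$. So the smoothness in the adaptivity scale can be arbitrarily close to two.
- (ii) By Theorem 3.1, the constant $\Lambda$ must tend to infinity as $\varepsilon\to0$.
- (iii) The dimension has not been optimized, and our sets $\mathcal A$ are not claimed to be finite. We do not know whether $s$ can be made arbitrarily small in one fixed dimension.

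Here is the idea of the proof. We split the variables into $m$ blocks. An operator acting mainly on one block tolerates oscillations of frequency $M$ in all other blocks, provided their amplitude is about $M^{-2}$. We use this to fill a cell with many small cells, in which the next block takes over. After $m$ rounds, lengths have shrunk by about $M^{1-m}$ and amplitudes by about $M^{-2m}$, while little volume is lost. This gives the exponent $2+\frac2{m-1}$.

### 4.1 The building blocks

Adding dummy variables, and their Laplacian to each operator, reduces Theorem 4.1 to the case $n=10^4m^4$. Write $z=(z_1,\dots,z_m)$ with blocks $z_i\in\mathbb R^k$, $k=n/m$, indexed modulo $m$. Let $\Delta_i$ be the Laplacian in $z_i$. For an integer $d\ge4$, put

$$W_j(z)=|z_j|^{2d^2}+\sum_{i\ne j}|z_i|^{2d}.$$

**Proposition 4.3.** *There are linear spaces $\mathcal T_{j,i}$ of operators in the variables $z_i$, for $j\in\{1,\dots,m,*\}$, integers $\beta,R\ge10$, and a function $v\in C^4(\mathbb R^n,\mathbb C)$, all depending only on $m$. For each $d$ there are real polynomials $U_1,\dots,U_m$. The following statements hold for all $i$ and $j$, with constants depending only on $m$ and $d$.*

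*(a) $\mathcal T_{j,i}$ annihilates $U_{j'}$ if $j'\ne j$, and it annihilates $v$ if $j\ne*$.*

*(b) $U_j$ has degree at most $2d+4$ in $z_{j-1}$. On $Q_1$, its derivatives of order at most four are $O(|z_j|^{2d^2-6}+\sum_{i\ne j}|z_i|^{2d-6})$.*

*(c) $\Delta_iU_j\gtrsim W_j$. For every $z_0$ there is $B\in\mathcal T_{j,i}$ with $\|B\|\le1/8$ such that $(\Delta_i-B)U_j$ vanishes at $z_0$ and*

$$(\Delta_i-B)U_j(z)\gtrsim\langle z_0\rangle^{-2}\,W_j(z)\,|z-z_0|^2\quad\text{for all }z.$$

*(d) Let $|z_0|\ge\varrho>0$. There is a linear map $a\mapsto B$ from $\mathbb R^{1+n}$ to $\mathcal T_{j,i}$ such that $BU_j$ has jet $a$ at $z_0$. With constants depending also on $\varrho$,*

$$\|B\|\lesssim\langle z_0\rangle|a|,\qquad|BU_j(z)|\lesssim\langle z_0\rangle|a|\,\langle z\rangle W_j(z).$$

*(e) $v=0$ on $Q_3$, and its derivatives of order at most four are $O(\langle z\rangle^\beta)$. Given $z_0$, $0\le\eta\le1$ and $|\omega|=1$, there is $B\in\mathcal T_{*,i}$ with $\|B\|\le1/8$ such that, for all $z$ and all $|\omega'|=1$,*

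$$(\Delta_i+\eta\Delta-B)\operatorname{Re}\big((\omega'-\omega)v\big)(z)\ge\tfrac14|\omega'-\omega|^2\,\mathbf 1_{\{z_0\notin Q_{R-3}\}}-C(\langle z\rangle+\langle z_0\rangle)^\beta|z-z_0|^2 .$$

The proof is given in the Appendix. The function $v$ gives different cells different Hessians near their boundaries. This allows us to remove the remainder of the previous generation in each cell separately.

### 4.2 The self-similar solution

*Proof (of Theorem 4.1).* *Step 1 (Profiles).* Let $d\ge\max\{4n+4,\beta+8\}$ be a multiple of $2n+2$. Choose $\delta>0$ small depending on $m,d$. Then let $1/\rho$ be an integer that is large depending on $m,d,\delta$. Implied constants are independent of $\delta$ and $\rho$; we write $C_\rho$ and $c_\rho$ for constants that are not. Set

$$\gamma=\frac{d^2}{2n+2},\qquad M=\rho^{-\gamma},\qquad\mu=\rho^{4d},\qquad\lambda=\mu M^{-2}.$$

Let $\mathcal N=\{0,\dots,M\rho^d-1\}^{n-k}$ and $N=\#\mathcal N\le M^n$. Enumerate the $N$-th roots of unity as $\omega_\nu$, $\nu\in\mathcal N$, and put

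$$v_\nu=\operatorname{Re}(\omega_\nu v),\qquad V_{j,\nu}=U_j+\mu v_\nu .$$

For given $j$, write $z=(y,x)$ with $y=z_j$. With $T=2R+8$, define

$$S_{j,\nu}(y',x')=\Big(\rho y',\ \frac{x'+T\nu}M\Big),\qquad\Omega_{j+1}=\{|y'|_\infty\le1/\rho,\ |x'|_\infty\le R+4\}.$$

The boxes $S_{j,\nu}(\Omega_{j+1})$, $\nu\in\mathcal N$, have disjoint interiors. On $S_{j,\nu}(Q_{R+1})$ we have $|y|\lesssim\rho$ and $|x|\lesssim\rho^d$, so these sets lie in $\mathring Q_{1/8}$. By (b) and (e),

$$\|V_{j+1,\nu}\|_{C^4(\Omega_{j+1})}+\|U_{j+1}\|_{C^4(\Omega_{j+1})}\lesssim\rho^{-2d-4}.\tag{4.1}$$

Let $\chi_{a,b}$ be a product of one-dimensional smooth cutoffs with values in $[0,1]$, equal to one for $|\cdot|_\infty\le a$ and supported in $|\cdot|_\infty<b$. Fix a smooth $T$-periodic function $0\le\Gamma\le1$ with $\Gamma(t)=0$ for $|t|\le R+1$ and $\Gamma(t)=1$ for $R+2\le|t|\le R+4$. Put $\Theta(x)=\sum_c\vartheta(x_c)$, where $\vartheta''(t)=\Gamma(Mt)$ and $\vartheta(0)=\vartheta'(0)=0$. Define

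$$g_j(z)=\delta\chi_{1,2}(z)\Theta(x)+\lambda\chi_{1/2,1}(y)\sum_{\nu\in\mathcal N}\chi_{R+2,R+3}(x')\,V_{j+1,\nu}(z'),\qquad z'=S_{j,\nu}^{-1}z,$$

$$J_{j+1,\nu}=\lambda^{-1}U_j\circ S_{j,\nu},\qquad\psi=\chi_{R-2,R-1},\qquad u_{j,\nu}=V_{j,\nu}+(1-\psi)J_{j,\nu}+g_j .$$

On $Q_3$ we have $u_{j,\nu}=U_j+g_j$, independently of $\nu$.

We record two estimates. By (b), and since $M^{2n+2}=\rho^{-d^2}$ and $d\ge15$,

$$\|J_{j,\nu}\|_{C^4(Q_{R+1})}\lesssim\lambda^{-1}\rho^{2d^2-6d}=M^{-2n}\rho^{d^2-10d}\le\rho\,\mu N^{-2}.\tag{4.2}$$

By (4.1), the second term of $g_j$ has $C^2$-norm $O(\rho^{2d-4})$, and its Hessian in $y$ has $C^2$-norm $O(\rho^{2d-6})$. Moreover, $\Theta$ is independent of $y$ and $\|\Theta\|_{C^2(Q_2)}\lesssim1$. Therefore

$$\|u_{j,\nu}-U_j\|_{C^2(Q_{R+1})}+\|D_y^2(u_{j,\nu}-U_j)\|_{C^2(Q_{R+1})}\lesssim\delta.\tag{4.3}$$

*Step 2 (Definition of $u$).* The function $\Theta$ is affine on $S_{j,\nu'}(Q_{R+1})$. Hence

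$$u_{j,\nu}\circ S_{j,\nu'}=\lambda(V_{j+1,\nu'}+J_{j+1,\nu'})+\text{affine}\quad\text{on }Q_{R+1}.\tag{4.4}$$

A *cell of generation $q$* is the image of $Q_R$ under a map $S=S_{1,\nu_1}\circ\dots\circ S_{q,\nu_q}$. Its *type* is $q+1$ modulo $m$. Starting from $u^{(0)}=u_{1,0}$ on $Q_{R+1}$, let

$$u^{(q)}=u^{(q-1)}+\lambda^q\sum_S\big(g_{q+1}-\psi J_{q+1,\nu_q}\big)\circ S^{-1},$$

where $S$ runs over generation $q$. The summands are supported in the disjoint sets $S(\mathring Q_{R-1})$. By (4.4) and induction,

$$u^{(q)}\circ S=\lambda^qu_{q+1,\nu_q}+\text{affine}\quad\text{on }Q_{R+1}.\tag{4.5}$$

The maps of generation $m$ have linear part $rI$, where $r=\rho M^{1-m}$. Define $\alpha$ and $n_E$ by $\lambda^m=r^{2+\alpha}$ and $N^m=r^{-n_E}$. Then

$$2+\alpha=\frac{m(2\gamma+4d)}{(m-1)\gamma+1},\qquad n_E=\frac{n(m-1)(\gamma-d)}{(m-1)\gamma+1}.$$

As $d\to\infty$, we have $\alpha\to\frac2{m-1}$ and $n_E\to n$. Fix $d$ so large that

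$$0<\alpha<s\qquad\text{and}\qquad n-n_E<\varepsilon(1-\alpha).\tag{4.6}$$

The correction of generation $q$ has $C^2$-norm at most $C_\rho r^{\alpha q/m}$. Hence $u=\lim u^{(q)}$ exists in $C^2$.

Let $E$ be the set of points that lie in a cell of every generation. It is a self-similar set with disjoint pieces, so $\dim E=n_E$. Outside $E$ the sum is locally finite, and $u$ is $C^4$. On $E$, (4.5) gives $D^2u=0$. Since $u_{1,\nu}$ is independent of $\nu$ on $Q_3$, every map $S$ of generation $m$ satisfies

$$u\circ S=r^{2+\alpha}u+\text{affine}\quad\text{on }Q_3.\tag{4.7}$$

In Steps 3–5 we find supporting operators for $u$ on $Q_{R-1}$.

*Step 3 (Two lower bounds).* Each map $S$ acts on each block by a dilation and a translation. Thus an operator in the variables $z_i$ changes only by a positive factor when we pass to the coordinates of a cell. The set $Q_{R-1}\setminus E$ is covered by the images under the maps $S$ of the sets

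$$P_j=Q_{R-1}\setminus\bigcup_\nu S_{j,\nu}(\mathring Q_{R-1}),$$

with $j$ the type of the cell. There the Hessian of $u$ is given by (4.5). To prove $Lu\ge0$ for an operator $L$ in one block, it therefore suffices to show $Lu_{j,\nu}\ge0$ on $P_j$ for all $j$ and $\nu$.

Let $L=\Delta_i-B$, where $B$ acts on $z_i$ and $\|B\|\le1/2$. By (e),

$$LV_{j,\nu}\ge LU_j-C\rho^{3d}\,\mathbf 1_{\{z\notin Q_3\}}\quad\text{on }\Omega_j.\tag{4.8}$$

Next, let $z\in Q_{R+1}$. Suppose that $LV_{j+1,\nu'}(z')\ge0$ whenever $z=S_{j,\nu'}z'$ with $z'\in\Omega_{j+1}$. We claim that then

$$Lu_{j,\nu}(z)\ge LU_j(z)-C\delta\,\mathbf 1_{\{z\notin Q_{1/2}\}}.\tag{4.9}$$

Outside $Q_{1/2}$ this follows from (4.3). On $Q_{1/2}$ we have

$$u_{j,\nu}-U_j=\delta\Theta(x)+\lambda\chi_{R+2,R+3}(x')V_{j+1,\nu'}(z'),\tag{4.10}$$

where the last term is absent outside the boxes $S_{j,\nu'}(\Omega_{j+1})$. Always $L\Theta\ge0$. If $i=j$, or if $|z_i'|_\infty\le R+2$, then $L$ does not differentiate the cutoff, and the last term contributes a nonnegative amount. Otherwise $\Gamma(Mx_c)=1$ for some coordinate $x_c$ of block $i$. Then $\delta L\Theta\ge\delta/2$, while the last term contributes $O(\rho^{2d-4})$. This proves (4.9).

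Taking $L=\Delta_i$ in (4.8) and (4.9), and using (c), we obtain

$$\Delta_iu\ge0\quad\text{for every }i.\tag{4.11}$$

In particular, the Laplacian supports $u$ at every point of $E$.

For any other point, consider the last cell that contains it in its interior. Let $j$ be the type of this cell, $u_{j,\nu}$ its profile in (4.5), and $z_0$ the local coordinate of the point. Then $z_0\in Q_R\setminus\bigcup_{\nu'} S_{j,\nu'}(\mathring Q_R)$.

In the next two steps, $\Delta$ denotes the Laplacian in the coordinates of cells of type $j$. These coordinates all agree up to homotheties and translations. So $\Delta$ is well defined up to a positive factor, and $\Delta u\ge0$ everywhere by (4.11).

*Step 4 (The case $z_0\notin Q_{1/4}$).* Fix $0<\eta_1\le1$ such that $\eta_1\|\Delta u_{j,\nu}\|_{C^2(Q_{R+1})}\le\delta$ for all $j$ and $\nu$. Take $B_1\in\mathcal T_{j,j}$ from (c). Take $B_2\in\mathcal T_{*,j}$ from (e), with $\eta=\eta_1$ and $\omega=\omega_\nu$. Let $B_3\in\mathcal T_{j,j}$ correspond to a vector $a$ as in (d), and set

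$$L=\Delta_j-B_1-B_2-B_3,\qquad A=L+\eta_1\Delta .$$

By (a), $Au_{j,\nu}=(\Delta_j-B_1)U_j+f$, where

$$f=-B_3u_{j,\nu}+(\Delta_j-B_1-B_2)(u_{j,\nu}-U_j)+\eta_1\Delta u_{j,\nu}.$$

By (4.3), the jet of $f$ at $z_0$ is an affine function of $a$ of the form $-a+O(\delta)a+O(\delta)$. We choose $a=O(\delta)$ so that it vanishes. Then $\|f\|_{C^2(Q_{R+1})}\lesssim\delta$, whence $|f(z)|\lesssim\delta|z-z_0|^2$. In particular, $Au_{j,\nu}(z_0)=0$.

*Points near $z_0$.* Let $|z-z_0|\le1/8$. Then $W_j(z)\gtrsim1$, so $Au_{j,\nu}(z)\gtrsim|z-z_0|^2$ by (c). For $\nu'\ne\nu$, (a), (e) and (4.2) give

$$A(u_{j,\nu'}-u_{j,\nu})(z)\ge c\mu N^{-2}\mathbf 1_{\{z_0\notin Q_{R-3}\}}-C\mu|z-z_0|^2-C\rho\mu N^{-2}\mathbf 1_{\{z\notin Q_{R-2}\}}.$$

If $z\notin Q_{R-2}$, then $z_0\notin Q_{R-3}$. Thus the first term dominates the third, and $Au_{j,\nu'}(z)\ge0$. Later generations do not change the Hessian at $z$, because $z\notin\mathring Q_{1/8}$. Hence $Au\ge0$ at these points for every cell of type $j$.

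*All other points.* It suffices to show $Lu\ge0$ there. By (a), (c) and (d),

$$LU_j(z)\gtrsim W_j(z)\quad\text{if }|z-z_0|\ge1/8,\qquad LU_{j'}=\Delta_jU_{j'}\gtrsim W_{j'}\quad\text{if }j'\ne j.$$

So (4.8) shows that $LV_{j',\nu'}\ge0$ on $\Omega_{j'}$ for $j'\ne j$, and that $LV_{j,\nu'}\ge0$ on $\Omega_j\setminus Q_{R+1}$. Now (4.9) gives $Lu_{j',\nu'}(z)\ge0$ for $z\in Q_{R+1}$ in each of the following cases:

- $j'=j$ and $|z-z_0|\ge1/8$;
- $j'=j-1$ and $z$ lies in none of the sets $S_{j-1,\nu''}(Q_{R+1})$;
- $j'\notin\{j-1,j\}$.

The omitted points of $P_{j-1}$ lie in the sets $S_{j-1,\nu''}(Q_{R+1}\setminus\mathring Q_{R-1})$. There $u$ is also described by a profile of type $j$, so they have already been treated. Thus $A$ supports $u$ at the given point.

*Step 5 (The case $z_0\in Q_{1/4}$).* We first find an operator $L'$ in the variables $z_j$ such that

$$L'V_{j+1,\nu'}\ge0\ \text{ on }\Omega_{j+1}\text{ for all }\nu',\qquad L'U_{j+1}\gtrsim W_{j+1}\ \text{ on }Q_{R-1}.\tag{4.12}$$

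If $z_0$ lies in none of the boxes $S_{j,\nu'}(\Omega_{j+1})$, take $L'=\Delta_j$.

Otherwise write $z_0=S_{j,\nu_0}z_0'$ with $z_0'\in\Omega_{j+1}\setminus\mathring Q_R$. At the point $z_0'$, take $B_1'\in\mathcal T_{j+1,j}$ from (c), and take $B_2'\in\mathcal T_{*,j}$ from (e) with $\eta=0$ and $\omega=\omega_{\nu_0}$. By (d), choose $B_3'\in\mathcal T_{j+1,j}$ so that

$$f'=\mu(\Delta_j-B_2')v_{\nu_0}-B_3'U_{j+1}$$

has zero jet at $z_0'$. Then $\|B_3'\|\lesssim\mu\rho^{-\beta-1}$. By (4.1) and $d\ge\beta+8$, we get $\|f'\|_{C^2(\Omega_{j+1})}\lesssim\rho^3$.

Put $L'=\Delta_j-B_1'-B_2'-B_3'$. Then $L'V_{j+1,\nu_0}=(\Delta_j-B_1')U_{j+1}+f'$ vanishes at $z_0'$. By (c) and (e), for all $\nu'$ and $z'\in\Omega_{j+1}$,

$$L'V_{j+1,\nu'}(z')\ge\big(c\rho^2W_{j+1}(z')-C\rho^3\big)|z'-z_0'|^2 .$$

This is nonnegative outside $Q_3$. On $Q_{R-1}$ we have $|z'-z_0'|\gtrsim\langle z_0'\rangle$, so (c) and (d) give $L'U_{j+1}\gtrsim W_{j+1}$. Since $v=0$ on $Q_3$, (4.12) follows.

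Now take $B_1\in\mathcal T_{j,j}$ from (c) at $z_0$, and let $L=L'-B_1$. By (a), the operator $L$ acts as $L'$ on $U_{j+1}$ and $V_{j+1,\nu'}$, as $\Delta_j-B_1$ on $U_j$, and as $\Delta_j$ on the remaining $U_{j'}$. Hence (4.10) gives $Lu_{j,\nu}(z_0)=0$.

By (4.8) and (4.12), $LV_{j',\nu'}\ge0$ on $\Omega_{j'}$ for all $j'$ and $\nu'$. So (4.9) applies everywhere. The set $P_{j'}$ omits a neighbourhood of the origin, and therefore $W_{j'}\ge c_\rho$ on it. We obtain

$$Lu_{j,\nu'}\ge c_\rho|z-z_0|^2\ \text{ on }P_j,\qquad Lu_{j',\nu'}\ge c_\rho\ \text{ on }P_{j'}\ \text{ for }j'\ne j.\tag{4.13}$$

It remains to make $L$ elliptic in all variables. Since $|z_0|\ge c_\rho$, (d) provides $B_4\in\mathcal T_{j,j}$ with $\|B_4\|\le C_\rho$ such that $B_4U_j$ and $\Delta u_{j,\nu}$ have the same jet at $z_0$. On $Q_{1/2}$ the profile is independent of $\nu$, and $B_4u_{j,\nu}=B_4U_j$ by (4.10) and (a). Consequently,

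$$|(\Delta-B_4)u_{j,\nu'}|\le C_\rho|z-z_0|^2\ \text{ on }P_j,\qquad|B_4u_{j',\nu'}|\le C_\rho\ \text{ on }P_{j'}.$$

Combine this with (4.13), using $\Delta u\ge0$ in the cells of type $j'\ne j$. It follows that $A=L+\eta_2(\Delta-B_4)$ supports $u$ at the given point, for a small $\eta_2>0$ independent of $z_0$.

The operators of Steps 4 and 5 are bounded, and their coefficient matrices are at least $\min\{\eta_1,\eta_2\}I$. Up to positive factors, only $m$ linear changes of variables are needed to return to the original coordinates. These operators therefore form a uniformly elliptic family, and $u$ solves an equation (1.1) on $Q=Q_3$.

*Step 6 (Loss of smoothness).* On $Q_3\setminus Q_2$ we have $u=U_1$, so $u$ is not affine. It is not a polynomial of degree $g\ge2$ either, because (4.7) would force $g=2+\alpha$.

There are $r^{-qn_E}$ maps $S$ of generation $mq$, and the cubes $S(Q)$ are disjoint. By (4.7), the error of best uniform approximation of $u$ by quadratic polynomials on each of them is $c\,r^{q(2+\alpha)}$ with $c>0$. This shows $E\subset\Sigma_s(u)$ and proves (i).

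Summing over these cubes gives, for every $\ell\ge3$,

$$\omega_\ell(u,r^q)_p\ge r^{q(2+\alpha+(n-n_E)/p)}\,\omega_\ell(u,1)_p,\qquad\omega_\ell(u,1)_p>0.$$

Together with (4.6), this proves (ii).

Finally, the sets $S(Q_3\setminus Q_2)$ are disjoint for all these $S$ and all $q$. Therefore

$$\int_{Q\setminus E}|D^3u|^p\ge\sum_{q\ge0}r^{q(n-n_E-(1-\alpha)p)}\int_{Q_3\setminus Q_2}|D^3U_1|^p .$$

By (4.6), the series diverges for $p\ge\varepsilon$. This proves (iii). ∎

### 4.3 Closed singular sets of positive measure

We now show that Theorem 3.1(ii) has no analogue for $\operatorname{Sing}_s(u)$. As in [5], we add small copies of a singular solution to a smooth background. Here the background uses extra variables to keep the equation concave.

**Theorem 4.4.** *Let $m\ge4$, $n=10^4m^4$ and $\frac2{m-1}<s<1$. Let $Z$ be a compact nowhere dense subset of an open cube $G\subset\mathbb R^n$. Some equation (1.1) has a solution $\hat u\in C^2(G\times\mathbb R^{n+2})$ with*

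$$Z\times\mathbb R^{n+2}\subset\operatorname{Sing}_s(\hat u).$$

*In particular, $\operatorname{Sing}_s(\hat u)$ can have positive Lebesgue measure.*

*Proof.* *Step 1.* Take the solution $u$ constructed above, with $\alpha<s$, and normalize $\operatorname{tr}A=1$ for $A\in\mathcal A$. Choose disjoint cubes $x_l+Q_{3r_l}\subset G\setminus Z$, with $r_l\le1$ and $r_l\to0$, that accumulate at every point of $Z$. Put

$$f=\sum_lf_l,\qquad f_l(x)=r_l^4\,(\chi_{1,2}u)\Big(\frac{x-x_l}{r_l}\Big).$$

Then $f\in C^2$ and $Z\subset\operatorname{Sing}_s(f)$. Also $|D^2f_l|\lesssim r_l^2$. Outside $x_l+Q_{r_l/8}$ we have $|D^3f_l|\lesssim r_l$ and $|D^4f_l|\lesssim1$.

We claim that for each $x_0$ there are $A\in\mathcal A$ and an affine function $\ell$ with uniformly bounded coefficients such that

$$\operatorname{tr}(AD^2f(x))\ge\ell(x)-C_0|x-x_0|^2,\quad\text{with equality at }x_0.$$

Summands whose cube does not contain $x_0$ satisfy $|D^2f_l(x)|\lesssim|x-x_0|^2$. This settles the case in which $x_0$ lies in no cube, with $\ell=0$.

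If $x_0\in x_l+Q_{r_l/2}$, take $\ell=0$, and let $A$ support $u$ at the corresponding point. Then $\operatorname{tr}(AD^2f_l)\ge0$ on $x_l+Q_{r_l}$, and $|D^2f_l(x)|\lesssim|x-x_0|^2$ elsewhere.

If $x_0$ lies in the rest of the $l$-th cube, take any $A$, and let $\ell$ be the first order Taylor polynomial of $\operatorname{tr}(AD^2f_l)$ at $x_0$. Use Taylor's formula for $|x-x_0|\le r_l/4$, and the bounds above otherwise. The claim follows.

*Step 2.* With new variables $t,y_0,\dots,y_n$ and a large constant $H$, set

$$\hat u=C_0^{-1}f(x)+|x|^2t^2-\frac{t^4}6+Ht\Big(y_0+\sum_{c=1}^nx_cy_c\Big).$$

Then

$$\operatorname{tr}(AD_x^2\hat u)+\Delta_{t,y}\hat u=C_0^{-1}\operatorname{tr}(AD^2f)+2|x|^2,\qquad\partial_t\partial_{y_0}\hat u=H,\qquad\partial_t\partial_{y_c}\hat u=Hx_c .$$

So we can subtract the affine function $C_0^{-1}\ell(x)+4x_0\cdot x-2|x_0|^2$ by adding mixed derivatives with coefficients $O(1/H)$. The resulting operators are uniformly elliptic. Applied to $\hat u$, each gives a function that is at least $|x-x_0|^2$ and vanishes for $x=x_0$. Hence $\hat u$ solves an equation (1.1). Since $\hat u-C_0^{-1}f$ is a polynomial, the proof is complete. ∎

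## 5 Appendix

We prove Proposition 4.3. The first lemma lets us work independently with many functions of a few variables.

Let $K=500m^3$, so that $k=20K$, and identify each block with $(\mathbb R^K)^{20}=(\mathbb C^K)^{10}$. Choose $K(K+1)/2$ unit vectors $e_l\in\mathbb R^K$ such that the matrices $e_le_l^T$ are linearly independent and any $K$ of the vectors form a basis. A generic choice has both properties.

Taking the scalar product of each $\mathbb R^K$-component with $e_l$ defines a map

$$\pi_l:\mathbb R^n\to(\mathbb R^{20})^m=(\mathbb C^{10})^m .$$

The target again consists of $m$ blocks, and $\Delta_i(g\circ\pi_l)=(\Delta_ig)\circ\pi_l$.

**Lemma 5.1.** *For each $l$ and each operator $B$ in block $i$ of $(\mathbb R^{20})^m$, there is an operator $B^l$ in $z_i$, depending linearly on $B$, such that $\|B^l\|\lesssim\|B\|$ and*

$$B^l(g\circ\pi_{l'})=\delta_{ll'}\,(Bg)\circ\pi_l\quad\text{for all }l'\text{ and }g.$$

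*Proof.* Choose a symmetric matrix $E_l$ with $e_{l'}^TE_le_{l'}=\delta_{ll'}$ for all $l'$. Take the coefficient matrix $B\otimes E_l$. ∎

We divide the indices $l$ into disjoint groups:

- For each $j\in\{1,\dots,m\}$ and each ordered pair $(w,\xi)$ of complex coordinates of $(\mathbb C^{10})^m$, possibly equal, we reserve $2K-1$ indices *of type $j$*.
- For each $a\in\{1,\dots,20\}$ and $h\in\{1,\dots,m\}$, we reserve $K$ indices *of type $*$*.

This uses fewer than $200m^3K+20mK\le K(K+1)/2$ indices. Let $\mathcal T_{j,i}$ be the span of the operators $B^l$ in block $i$ with $l$ of type $j$. The polynomial $U_j$ will be a sum of functions $g\circ\pi_l$ with $l$ of type $j$, and $v$ will be such a sum with $l$ of type $*$. Thus (a) follows from Lemma 5.1.

*Proof (of Proposition 4.3(b)–(d)).* *Step 1.* Denote the complex coordinates of $(\mathbb C^{10})^m$ by $X_{i,a}$. Fix an index $l$ of type $j$, with pair $(w,\xi)$. Put $\kappa=d^2$ if $w$ belongs to block $j$, and $\kappa=d$ otherwise.

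Choose distinct $a_0,\dots,a_6$ different from the second indices of $w$ and $\xi$, and set $\zeta_h=\sum_iX_{i,a_h}$. Let $f_1=w^\kappa$ and $f_2=w^\kappa\xi$. At most three of the functions $\zeta_0\,\partial_Xf_p$, with $X\in\{w,\xi\}$ and $p\in\{1,2\}$, are nonzero. Call them $g_1,g_2,g_3$, adding a zero if necessary. Put

$$(\sigma_1,\dots,\sigma_6)=(f_1^2,\ f_1f_2,\ f_2^2,\ g_1^2,\ g_2^2,\ g_3^2),$$

$$\Phi_l=\tfrac14|\zeta_0|^2\big(|f_1|^2+|f_2|^2\big)+H\operatorname{Re}\sum_{h=1}^6\sigma_h\zeta_h^2,$$

where $H$ is a large constant depending on $m$. Define $U_j=\sum_l\Phi_l\circ\pi_l$, summed over the indices of type $j$.

Each $\Phi_l$ has degree $2\kappa+4$ and vanishes to order $2\kappa-2$ in $w$. If $\kappa=d^2$, its degree in block $j-1$ is at most six. This proves (b).

The second term of $\Phi_l$ is pluriharmonic. Therefore

$$\Delta_i\Phi_l=|f_1|^2+|f_2|^2+{\sum}'|g_h|^2,\tag{5.1}$$

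where $\sum'$ runs over those $g_h$ whose variable $X$ lies in block $i$.

The complex derivative $\partial^2_{X_{i,a_h}}\Phi_l$ equals $H\sigma_h$. By Lemma 5.1, every function $\sum_{l,h}\operatorname{Re}(c_{l,h}\,\sigma_h\circ\pi_l)$ is therefore of the form $BU_j$, with $B\in\mathcal T_{j,i}$ and $\|B\|\lesssim H^{-1}\max|c_{l,h}|$.

*Step 2.* A nonzero vector in $\mathbb C^K$ is annihilated by at most $K-1$ of the $e_l$. So for any group of $2K-1$ indices, homogeneity and compactness give

$$\sum_l|e_l\cdot X|^{2\kappa}|e_l\cdot Y|^2\gtrsim|X|^{2\kappa}|Y|^2\quad\text{for all }X,Y\in\mathbb C^K .$$

Write $w_l=w\circ\pi_l$ and $\xi_l=\xi\circ\pi_l$. Summing over all pairs $(w,\xi)$, we get

$$\sum_l|w_l(z)|^{2\kappa}|\xi_l(z')|^2\gtrsim W_j(z)\,|z'|^2.\tag{5.2}$$

In particular $\sum_l|w_l|^{2\kappa}\gtrsim W_j$, and (5.1) gives $\Delta_iU_j\gtrsim W_j$.

Now fix $z_0$. For each $l$, let $w_0$ and $\xi_0$ be the values of $w_l$ and $\xi_l$ at $z_0$. Choose numbers $\theta$ and $c_h$ of modulus one such that $\theta w_0^\kappa\ge0$ and $c_hg_h(\pi_lz_0)^2\ge0$. By Step 1, we can choose $B$ so that the $l$-th term of $BU_j$ is

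$$\operatorname{Re}\frac{\theta^2(f_1+\bar\xi_0f_2)^2}{1+|\xi_0|^2}+{\sum}'\operatorname{Re}(c_hg_h^2).$$

The coefficients are bounded, so $\|B\|\le1/8$ for large $H$. At $z_0$ this expression equals (5.1). At any point, the difference between (5.1) and this expression is at least

$$|w|^{2\kappa}\Big(1+|\xi|^2-\frac{|1+\bar\xi_0\xi|^2}{1+|\xi_0|^2}\Big)=\frac{|w|^{2\kappa}|\xi-\xi_0|^2}{1+|\xi_0|^2}.$$

Together with (5.2), this proves (c).

*Step 3.* For (d) we use only $\sigma_1=w^{2\kappa}$ and $\sigma_2=w^{2\kappa}\xi$. Both are $O(\langle z\rangle W_j(z))$.

The functions $\operatorname{Re}\big(c_lw_l^{2\kappa}(\xi_l-\xi_l(z_0))\big)$ vanish at $z_0$. By (5.2), their sums realize any gradient $p$ at $z_0$, with coefficients $c_l$ that are linear in $p$ and satisfy $|c_l|\lesssim|p|$ for $|z_0|\ge\varrho$.

To prescribe the value, choose $l$ with $|w_l(z_0)|\gtrsim|z_0|$. The function $\operatorname{Re}\big(w_l^{2\kappa}/w_l(z_0)^{2\kappa}\big)$ equals one at $z_0$ and has bounded gradient there. Combining the two constructions proves (d). ∎

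For the last part we use oscillations of increasing frequency in alternating variables. This device comes from the counterexamples to unique continuation of Pliś [17] and Miller [14].

*Proof (of Proposition 4.3(e)).* *Step 1.* Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For $1<b\le2$ and an integer $\beta\ge10$, define

$$\varphi(t,\theta_0,\theta_1)=t^\beta\sum_{p\in\mathbb Z}\chi(\log_bt-p)\,\exp\big(\mathrm i\beta b^{-p}\theta_{p\bmod2}\big)\quad\text{for }t>0,$$

and $\varphi=0$ for $t\le0$. At most two terms are nonzero at each point, and they satisfy $b^{-1}<tb^{-p}<b$. Hence $|D^q\varphi|\lesssim t^{\beta-q}$, and $\varphi\in C^4$. Direct differentiation gives

$$|\Delta\varphi|\le2\beta^2t^{\beta-2}\big(b^2-1+C_b/\beta\big),\tag{5.3}$$

with $C_b$ independent of $\beta$.

Given $t>0$, choose $p$ with $|\log_bt-p|\le1/2$, and put $\theta=\theta_{p\bmod2}$. Near this $t$, only the $p$-th term depends on $\theta$. At $t$ we therefore have

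$$\partial_\theta^2\varphi=-\beta^2b^{-2p}t^\beta e^{\mathrm i\beta b^{-p}\theta},\qquad\partial_t\partial_\theta\varphi=\mathrm i\beta^2b^{-p}t^{\beta-1}e^{\mathrm i\beta b^{-p}\theta}.\tag{5.4}$$

These two complex numbers are orthogonal, and each has modulus at least $\frac12\beta^2t^{\beta-2}$.

*Step 2.* Let $Y_{i,a}$ be the real coordinates of $\pi_lz$, with $a$ taken modulo $20$. For an index $l$ of type $*$ in the group $(a,h)$, put

$$(\tau_l,\theta_{0,l},\theta_{1,l})=\sum_i(1+\delta_{ih})\,(Y_{i,a},Y_{i,a+1},Y_{i,a+2}).$$

The linear forms $\tau_l$ span the dual of $\mathbb R^n$. Choose $R_0$ such that all $|\tau_l|\le R_0$ on $Q_3$. Then choose $R$ such that $\max_l|\tau_l|\ge R_0+1$ outside $Q_{R-3}$. Set

$$t_l=(|\tau_l|-R_0)_+,\qquad v^l=\varphi(t_l,\theta_{0,l},\theta_{1,l}),\qquad v=\sum_lv^l .$$

Then $v$ vanishes on $Q_3$ and has the required growth.

In each block, the gradients of $\tau_l$, $\theta_{0,l}$ and $\theta_{1,l}$ are orthogonal and have the same length, which is one or two. Thus $(\Delta_i+\eta\Delta)v^l$ equals $\Delta\varphi$ times a factor bounded in terms of $m$.

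By (5.4) and Lemma 5.1, there is $c_0(m)>0$ with the following property. The values $Bv^l(z_0)$ can be prescribed independently in the discs of radius $c_0\beta^2t_l(z_0)^{\beta-2}$, with $B\in\mathcal T_{*,i}$ and $\|B\|\le1/8$.

In (5.3), first take $b$ close to one, and then take $\beta$ large. We can then choose $B$ so that $A=\Delta_i+\eta\Delta-B$ satisfies

$$Av(z_0)=-\bar\omega\,\Xi,\qquad\Xi=\sum_lt_l(z_0)^{\beta-2}.$$

Let $\varrho=\langle z\rangle+\langle z_0\rangle$. Then $|\nabla Av(z_0)|^2\lesssim\Xi\varrho^\beta$, and $|D^2Av|\lesssim\varrho^\beta$ on the segment from $z_0$ to $z$. Since $\operatorname{Re}\big((\omega-\omega')\bar\omega\big)=\frac12|\omega'-\omega|^2$, Taylor's formula and Young's inequality give

$$\begin{aligned}A\operatorname{Re}\big((\omega'-\omega)v\big)(z)&\ge\tfrac12|\omega'-\omega|^2\,\Xi-C|\omega'-\omega|\,(\Xi\varrho^\beta)^{1/2}|z-z_0|-C\varrho^\beta|z-z_0|^2\\&\ge\tfrac14|\omega'-\omega|^2\,\Xi-C\varrho^\beta|z-z_0|^2 .\end{aligned}$$

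Finally, $\Xi\ge1$ if $z_0\notin Q_{R-3}$. This proves (e). ∎
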